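\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lea}{\lessapprox}

\title[Gravity-capillary waves in translation invariant spaces]{Global
Gravity-Capillary Waves for One and Two Fluids in Translation Invariant Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gravity-capillary waves on a two dimensional interface have a dispersion
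relation which degenerates on a circle, as well as a large set of three-wave
resonances. The known global solutions concern a single fluid, and require data
which is localized around one point and smooth with respect to rotations.

We prove global existence, uniform Sobolev bounds and scattering for the full
system in infinite depth, for all data which is small in $H^N\cap L^q$ with $q$
close to $1$. No weights, vector fields or null conditions are assumed. The
$L^q$ bound may be replaced by H\"older continuity of the Fourier transform, of
any positive order, which allows arbitrarily slow polynomial decay of the energy
at infinity. The result holds for water waves, and also for the vortex sheet
between two fluids with any stable density ratio.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

We study the Cauchy problem
\begin{equation}\label{eq:system}
\left\{
\begin{array}{l}
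\partial_t h=\delta\cH/\delta\phi,\qquad \partial_t\phi=-\delta\cH/\delta h,\\[1ex]
(h,\phi)(0,x)=(h_0,\phi_0)(x),\qquad x\in\R^2,
\end{array}
\right.
\end{equation}
with the Hamiltonian
\[
\cH=\int_{\R^2}\Big(\tfrac12\phi\, G(h)\phi+\tfrac12h^2+\sqrt{1+|\nabla h|^2}-1\Big)dx .
\]

Here $y=h(t,x)$ is the interface between two infinitely deep, irrotational ideal
fluids, which move under gravity and surface tension. The lower fluid has density
$\varrho_-$ and the upper one has density $\varrho_+$, with
$0\le\varrho_+<\varrho_-$. Units are chosen so that $\varrho_-+\varrho_+$,
$g(\varrho_--\varrho_+)$ and the surface tension all equal $1$. The symmetric
operator $G(h)$ is defined by
\begin{equation}\label{eq:kinetic}
\int\phi\,G(h)\phi\,dx=\min\Big(\varrho_-\int_{y<h}|\nabla\varphi_-|^2
+\varrho_+\int_{y>h}|\nabla\varphi_+|^2\Big),
\end{equation}
the minimum being taken over potentials with
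$\varrho_-\varphi_--\varrho_+\varphi_+=\phi$ on the interface. For this form of
the Euler equations see \cite{BB}. If $\varrho_+=0$, then $G(h)$ is the
Dirichlet-Neumann operator and \eqref{eq:system} is the gravity-capillary
water-wave system. If $\varrho_+>0$, then the interface is a vortex sheet.

In the unknown $u=\la D\ra h+i|D|^{1/2}\phi$ the system reads
\begin{equation}\label{eq:u}
\partial_tu=-i\omega(D)\nabla\cH(u)=-i\omega(D)\big(u+M(u)\big),\qquad
\omega(\xi)=\sqrt{|\xi|+|\xi|^3},
\end{equation}
where $M$ is at least quadratic. Three features of $\omega$ make the long time
problem difficult:
\begin{enumerate}
\item Degeneracy: its Hessian is singular on the circle
$|\xi|=r_0=(2/\sqrt3-1)^{1/2}$, so linear waves decay only like $t^{-5/6}$.
\item Resonances: the relation $\omega(\xi_1+\xi_2)=\omega(\xi_1)+\omega(\xi_2)$
holds on a hypersurface, so a normal form cannot remove the quadratic terms.
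\item Second harmonics: this hypersurface contains the points $\xi_1=\xi_2$,
$|\xi_1|=r_1=1/\sqrt2$, at which the two incoming waves travel together.
\end{enumerate}

Our motivation comes from the work of Fu and Tataru \cite{FT}. They isolated the
first feature in a semilinear cubic model, and proved scattering for small $L^2$
data under a null condition on the degenerate circle. Their result raises the
question of whether \eqref{eq:system} itself has a global theory in a translation
invariant class of data.

For localized data, global three dimensional water waves were constructed in
\cite{GMS1,Wu} for gravity alone, and in \cite{GMS2,Wang} for surface tension
alone. The case of both forces, with $\varrho_+=0$, is due to Deng, Ionescu,
Pausader and Pusateri \cite{DIPP}. Their data carries a weight close to $|x|$,
together with a large number of rotation vector fields. For gravity alone the
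localization was reduced to an arbitrarily small power by Zheng \cite{Zheng}, and
was recently removed by Ifrim, Pineau and Tataru \cite{IPT}. None of the three
features above is present in that problem. When $\varrho_+>0$ there is a local
theory \cite{AM,SZ,Lannes}, but we know of no global result.

The local statement that we need follows from the energy estimate of Section
\ref{s:ham}:

\begin{theorem}[Local well-posedness]\label{t:local}
Let $N=3n/2$, with $n\ge10$ an integer. If $\|u_0\|_{H^N}$ is small enough, then
\eqref{eq:u} has a unique solution in $L^\infty([0,1];H^N)\cap C([0,1];H^{N-1})$
with $u(0)=u_0$, and $\|u(t)\|_{H^N}\lesssim\|u_0\|_{H^N}$.
\end{theorem}

For $0<\alpha<1$ let $X^\alpha$ be the space of sums
\[
v=\sum_jc_jv_j(\cdot-x_j),\qquad x_j\in\R^2,\qquad
\|\widehat{v_j}\|_{C^\alpha(\R^2)}\le1,
\]
normed by the infimum of $\sum|c_j|$. It is translation invariant, and it contains
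both $L^1$ and all functions with Fourier transform in $C^\alpha$. We can now
state the main theorem.

\begin{theorem}[Global solutions for small data]\label{t:global}
Let $0\le\varrho_+<\varrho_-$ and $0<\alpha<1$. There exist $N$, $q>1$,
$\theta>0$ and $\e_0>0$ with the following property. If
\[
\e:=\|u_0\|_{H^N}+\|u_0\|_{L^q+X^\alpha}\le\e_0,
\]
then the solution of \eqref{eq:u} is global, and for all $t\ge0$
\[
\|u(t)\|_{H^N}\lesssim\e,\qquad\|u(t)\|_{W^{3,\infty}}\lesssim\e\la t\ra^{-\theta}.
\]
Moreover, there is $u_+\in H^N$ such that
\[
\|u(t)-e^{-it\omega(D)}u_+\|_{L^2}\lesssim\e\la t\ra^{-\theta}.
\]
\end{theorem}

\begin{remark}
The theorem applies to any summable family of bumps, uniformly in their
positions. It also applies to slowly decaying data such as
$\e\sum_{j\in\Z^2}\pm\la j\ra^{-1-2\alpha}\psi(x-j)$ with $\psi\in C_0^\infty$,
whose Fourier transform is in $C^\alpha$ for almost every choice of signs. The
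$H^N$ norm stays bounded, whereas the bound in \cite{DIPP} grows slowly. On the
other hand, our decay rate is much weaker than the one obtained there.
\end{remark}

\begin{remark}
We do not reach data which is only small in $H^N$, and there the problem is no
longer perturbative. Indeed, let $\widehat{u_0}=\eta^{-1}$ on the disc of radius
$\eta$ around $(r_1,0)$, and $\widehat{u_0}=0$ elsewhere. At time
$t=c\eta^{-2}$ the Fourier transform of the quadratic Duhamel term has size
$\eta^{-2}$ on an $\eta^2\times\eta$ rectangle around $(2r_1,0)$. Its $L^2$ norm
is therefore at least of order $\eta^{-1/2}$.
\end{remark}

The proof has three ingredients. First, we write the solution as a sum of pieces
with arbitrary centers, and control each piece by a radial majorant of its
space-time Fourier transform. This reduces most multilinear estimates to positive
integrals over the side lengths of a triangle. Second, one interaction gains
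nothing at the level of majorants, but does gain in $L^2$, and we transfer this
gain by iterating Duhamel's formula a fixed number of times. Third, we estimate
the energy at frequency $\lambda$ on $\lambda^{3/2}$ subintervals of each dyadic
time interval, on which the quasilinear terms are perturbative.

Several ideas are borrowed. The determinant $\Upsilon$ in Section \ref{s:L2}, and
the fact that the high frequency symbol improves on the resonant set, are central
in \cite{DIPP}. Integration by parts away from equal group velocities is part of
the method of \cite{GMS1}. Energies built from time derivatives appear in
\cite{RT,Lannes,PTV}, and frequency dependent time intervals in \cite{KTz,IKT}.
Hypotheses of $L^1$ type go back at least to \cite{KP}, and data with several
centers is studied for wave equations in \cite{AP}.

Section \ref{s:ham} treats the Hamiltonian, and Section \ref{s:spaces} the
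function spaces. The multilinear estimates are in Sections \ref{s:bilinear} and
\ref{s:L2}. They are applied to the solution in Sections \ref{s:nonlinear} and
\ref{s:energy}, and the theorems are proved in Section \ref{s:main}.

\bigbreak
\noindent{\bf Notations:}
We use the real inner product $\la f,g\ra=\mathrm{Re}\int f\bar g$, and
multilinear always means real multilinear. We write $\rho=|\xi|$ and
$\rho_j=|\xi_j|$. The letter $\omega$ stands also for the function of $\rho$ and
for $\omega(D)$; note that $\omega'\gtrsim1$. The smooth dyadic projections are
$P_\lambda$, $\lambda\in2^\Z$. We set $u_1=P_{\le1}u$, and $u_\lambda=P_\lambda u$
for $\lambda\ge2$. The \emph{profile} of $w(t)$ is $e^{it\omega}w(t)$, and $w$ is
\emph{free} if its profile is constant. The \emph{modulation} $\tau$ is the
variable in
\[
\widetilde w(\tau,\xi)=\int e^{-it\tau}e^{it\omega(\xi)}\widehat w(t,\xi)\,dt .
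\]
Constants implied by $\lesssim$ may depend on all the fixed parameters. In
exponents, $C$ and $c_0$ denote large and small positive \emph{absolute}
constants, which may change from line to line.

\section{The Hamiltonian and the Energy}\label{s:ham}

\begin{lemma}\label{l:M}
Let $W$ be either $H^2$, or $W^{1,r}$ with $2<r<\infty$. For $u$ small in $H^2$,
\[
\cH=\tfrac12\|u\|_{L^2}^2+\sum_{k\ge3}\cH_k(u,\dots,u),\qquad
M(u)=\sum_{k\ge2}M_k(u,\dots,u).
\]
The forms $\la v_0,M_k(v_1,\dots,v_k)\ra=(k+1)\cH_{k+1}(v_0,\dots,v_k)$ are
symmetric and translation invariant. For some $K=K(W)$ and all $\lambda\in2^\Z$,
\begin{gather}
\|M_k(v_1,\dots,v_k)\|_{B}\le K^k\|v_1\|_{B}\prod_{j\ge2}\|v_j\|_W,
\qquad B=L^2\text{ or }W,\label{eq:M2}\\
\|P_\lambda M_k(v_1,\dots,v_k)\|_{L^1}\le K^k\prod_j\|v_j\|_{H^2},\label{eq:M1}\\
\|P_\lambda M_k(u,\dots,u)\|_{L^1}\le K^k\|u\|_{L^4}^4\|u\|_{H^2}^{k-4},
\qquad k\ge4.\label{eq:M4}
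\end{gather}
\end{lemma}

\begin{proof}
Put $y=z+h(x)$. The integrand in \eqref{eq:kinetic} becomes
$(I+Q)\nabla_{x,z}\varphi\cdot\nabla_{x,z}\varphi$, where the symmetric matrix $Q$
is the sum of a linear and a quadratic function of $\nabla h$. We regard vector
fields as functions of $x$ with values in $L^2(\varrho\,dz)^3$, where
$\varrho=\varrho_\pm$ for $\pm z>0$. For $h=0$ the minimizer has the piecewise
gradient $e=-\mathrm{sgn}(z)\nabla_{x,z}e^{-|z||D|}\phi$. Let $\Pi$ be the
orthogonal projection onto the piecewise gradients of potentials with
$\varrho_-\varphi_-=\varrho_+\varphi_+$ at $z=0$. In general the minimizer solves
$\nabla\varphi=e-\Pi Q\nabla\varphi$, so
\begin{equation}\label{eq:chain}
\int\phi\,G(h)\phi\,dx=\|e\|^2+\sum_{p\ge0}(-1)^p\la e,Q(\Pi Q)^pe\ra .
\end{equation}

The maps from $(\mathrm{Re}\,u,\mathrm{Im}\,u)$ to $\nabla h$ and $e$ are
multipliers obeying the Mikhlin bounds. So is $\Pi$. Indeed, its symbol is the
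projection onto all piecewise gradients, which is explicit after reflection and
Fourier transform in $z$, minus the rank one projection in the direction of $e$.
By the Hilbert space valued Mikhlin theorem these operators are bounded on $L^p$,
$1<p<\infty$, and on the algebra $W$.

Choose any two factors in a term of \eqref{eq:chain} and place them in $L^2$. The
two outer parts of the product are then bounded in $W$, and the part between the
chosen factors is a bounded operator on $L^2$. This gives \eqref{eq:M2} for
$B=L^2$. Next, each term of $M_k$ is a Mikhlin multiplier applied to a pointwise
product of at least two expressions of lower degree. This gives \eqref{eq:M2} for
$B=W$. It also gives \eqref{eq:M1} and \eqref{eq:M4}, since the $L^2$ or $L^4$
factors can be chosen so that they do not all lie in the same expression. The
surface energy is a power series in $\nabla h$, and obeys the same bounds.
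\end{proof}

We need the first two terms explicitly. The Dirichlet-Neumann operator of the
lower fluid is $G_-(h)=|D|+G_1+G_2+\cdots$, where \cite{CS}
\[
G_1=-\nabla\cdot h\nabla-|D|h|D|,\qquad
G_2=|D|h|D|h|D|+\tfrac12(\Delta h^2|D|+|D|h^2\Delta).
\]
Set $A=\varrho_--\varrho_+$. Since
$G(h)^{-1}=\varrho_-G_-(h)^{-1}+\varrho_+G_-(-h)^{-1}$, we get
\[
G(h)=|D|+AG_1+G_2-(1-A^2)G_1|D|^{-1}G_1+\cdots .
\]
In particular
\begin{equation}\label{eq:H3}
\cH_3(u,u,u)=\frac A2\int h\big(|\nabla\phi|^2-(|D|\phi)^2\big)dx .
\end{equation}
Thus $M_2$ and $M_3$ are finite sums of multilinear multipliers, acting on the
inputs or their conjugates. Denote their symbols by $m_k(\xi_0,\dots,\xi_k)$, with
$\sum\xi_j=0$. Then $m_2$ is a combination of the terms
\[
\la\rho_i\ra^{-1}(\rho_j\rho_l)^{1/2}\,|\xi_j/\rho_j+\xi_l/\rho_l|^2,
\qquad\{i,j,l\}=\{0,1,2\},
\]
and $|\xi_j/\rho_j+\xi_l/\rho_l|\lesssim\rho_i/\rho_{\max}$. In $m_3$ the sums
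$\xi_i+\xi_j$ enter only through Lipschitz factors, homogeneous of degree one.
Hence, if all frequencies are $\lesssim L$ with $L\ge1$,
\begin{gather}
|m_2|+\rho_j|\nabla_{\xi_j}m_2|\lesssim L^C\rho_{\min}^{1/2},\qquad
|m_3|+\rho_j|\nabla_{\xi_j}m_3|\lesssim L^C,\label{eq:symbols}\\
|\cH_3(v,w,w')|\lesssim L^C\|v\|_{L^\infty}\|w\|_{L^2}\|w'\|_{L^2}.\label{eq:H3inf}
\end{gather}

\begin{proposition}\label{p:E}
Let $N=3n/2$, and let $u$ be a solution which is small in $L^\infty H^N$. Then
$E=\la\partial_t^nu,\partial_t^n\nabla\cH(u)\ra$ satisfies
\begin{equation}\label{eq:E1}
E=\|\omega^nu\|_{L^2}^2+O(\|u\|_{H^N}^3),\qquad|E'|\lesssim\|u\|_{H^N}^3 .
\end{equation}
More precisely, for some constants $c_j$ and any $2<r<\infty$,
\begin{equation}\label{eq:E2}
E'=\sum_{\substack{j_1+j_2+j_3=2n+1\\ j_1,j_2,j_3\ge1}}
c_j\cH_3\big((i\omega)^{j_1}u,(i\omega)^{j_2}u,(i\omega)^{j_3}u\big)
+O\big(\|u\|_{W^{3,r}}^2\|u\|_{H^N}^2\big).
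\end{equation}
\end{proposition}

\begin{proof}
Let $z_j=\partial_t^ju$, and write $\partial_t^j\nabla\cH(u)=\cH''(u)z_j+R_j$. Since
$i\omega$ is skew, $\la z_{n+1},\partial_t^n\nabla\cH(u)\ra=0$. Since $\cH''(u)$ is
symmetric, it follows that
\begin{equation}\label{eq:Edot}
E'=\la z_n,R_{n+1}\ra-\la z_{n+1},R_n\ra .
\end{equation}
This is a sum of terms $\cH_p(z_{j_1},\dots,z_{j_p})$ with $\sum j_i=2n+1$, in
which \emph{at least three} of the $j_i$ are positive.

Use the equation to eliminate all time derivatives. A term of degree $k$ in $u$
becomes a tree with $k$ leaves, whose vertices are forms $\cH_p$ and whose edges
carry $2n+1$ copies of $i\omega$ in total. The sum of the coefficients of these
terms grows at most exponentially in $k$. Decompose the leaves dyadically, with
frequencies $\lambda_1\ge\lambda_2\ge\dots\ge1$. Then $\lambda_1\lesssim k\lambda_2$,
and each $\omega$ acts at frequencies $\lesssim k\lambda_1$. One of the arguments
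$z_{j_i}$ with $j_i\ge1$ contains neither of the two highest leaves, so one copy
of $\omega$ acts at frequencies $\lesssim k\lambda_3$. Apply \eqref{eq:M2} with
$B=L^2$ along the path joining the two highest leaves, and with $B=W$ elsewhere.
Up to a factor exponential in $k$, the term is bounded by
\[
\lambda_1^{3n}\lambda_3^{3/2}\|u_{\lambda_1}\|_{L^2}\|u_{\lambda_2}\|_{L^2}
\prod_{j\ge3}\|u_{\lambda_j}\|_W .
\]
Summation gives the bounds for $E'$. The same argument, with $2n$ copies of
$\omega$, gives the bound for $E$.

These estimates also show that $z_n$, $\partial_tR_n$ and $\omega R_n$ belong to
$L^\infty L^2$, and that $\cH''(u)$ is Lipschitz in time as an operator on $L^2$.
So \eqref{eq:Edot} is justified, in the sense of distributions, by mollifying in
time and applying Friedrichs' lemma.
\end{proof}

\section{Function Spaces}\label{s:spaces}

Let $\beta=\min(\alpha/2,1/100)$ and $s=21/10$. We fix
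\[
1\gg\delta_1\gg\delta\gg\gamma\gg\delta_2\gg\delta_3\gg\kappa>0,
\]
each sufficiently small in terms of $\beta$ and of the preceding ones. We then take
$r=1/\delta_2$, $q=1+\kappa/40$ and $N=3n/2\ge100/\kappa$.

We work on a time interval $[0,T^*]$. Let $J_1$ be its intersection with $[0,2]$,
and $J_T$ its intersection with $[T,2T]$ for $T=2,4,\dots$. Let $\Lambda$ be the
least dyadic number $\ge T^\kappa$. We write $X\lea Y$ for
$X\lesssim\Lambda^CY$; this absorbs powers of $\log T$. In Sections
\ref{s:bilinear} and \ref{s:L2}, $T$ is large. The Duhamel operator is
\[
I_T(f)(t)=-i\int_{J_T\cap[0,t]}e^{-i(t-t')\omega}\omega f(t')\,dt' .
\]
It vanishes before $J_T$ and is free after $J_T$.

\begin{definition}
For an interval $I$, $\|w\|_{V(I)}$ is the sum of $\sup_I\|w(t)\|_{L^2}$ and the
quadratic variation in $L^2$ of the profile of $w$ over $I$.
\end{definition}

We use two standard facts about this $V^2$ norm, see \cite{HHK}. First, the
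quadratic variation is bounded by the supremum of
$|\int_I\la(\partial_t+i\omega)w,w'\ra dt|$ over $\|w'\|_{V(I)}\lesssim1$. Second,
let $I\subset J_T$, let $\|w\|_{V(I)}\le1$, and extend $w$ by zero. Then its profile
$f$ satisfies $\|f(\cdot+t)-f\|_{L^2_{t,x}}\lesssim|t|^{1/2}$. Consequently, for
$1<p\le2$,
\begin{equation}\label{eq:Vmod}
\|1_{|\tau|\le\mu}\widetilde w\|_{L^1_\tau L^2_\xi}\lesssim\log(2+T\mu),\qquad
\|1_{|\tau|>\mu}\widetilde w\|_{L^p_\tau L^2_\xi}\lesssim\mu^{1/p-1}.
\end{equation}
By the first bound, the low modulation part of $w$ is a superposition of waves
$e^{it\tau}e^{-it\omega}f_\tau$, which we call modulated free waves.

\begin{definition}[Majorants]
A function $F(\tau,\rho)\ge0$ is a \emph{majorant} of $w$ on $J_T$ if
\[
\rho^{1/2}|\widetilde{1_Iw}(\tau,\xi)|\le F(\tau,\rho)
\qquad\text{for every interval }I\subset J_T .
\]
For functions of $\rho$ we set
\[
\|g\|_Y=\|g\|_{L^6(d\rho)}+\|g\|_{L^\infty(\Sigma)},\qquad
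\Sigma=(0,\tfrac14]\cup[\tfrac12,1].
\]
Let $\la\tau\ra_T=|\tau|+T^{-1}$. We define $\|F\|_{\cM}$ and $\|F\|_{\cN}$ as the
infimum of
$\sup_\tau\|F^\flat(\tau,\cdot)\|_Y+\|F^\sharp\|_{L^s_{\tau,\rho}}$ over all bounds
\[
F\le\la\tau\ra_T^{-1}F^\flat+F^\sharp,\qquad\text{respectively}\qquad
F\le F^\flat+|\tau|F^\sharp,
\]
in which $F^\sharp$ vanishes outside $0<|\tau|\le\Lambda^2$.
\end{definition}

Note that $r_1$ is an interior point of $\Sigma$, while $r_0$ and $2r_1$ lie outside
$\Sigma$. The counterpart of \eqref{eq:Vmod} is as follows. Let $\|F\|_{\cM}\le1$,
with $\rho\lesssim\Lambda$ on the support, and let $\mu\le1$. Then
$F\le F^{lo}+F^{hi}$, where $F^{lo}=1_{|\tau|\le\mu}\la\tau\ra_T^{-1}F^\flat$ and
\begin{equation}\label{eq:Fmod}
\|F^{lo}\|_{L^1_\tau Y}\lea1,\qquad
\|F^{hi}\|_{L^p_\tau L^s_\rho}\lea\mu^{1/p-1},\quad1<p\le s .
\end{equation}

\begin{definition}[Atoms]
Given $x_0\in\R^2$ and $R\ge1$, let $\mathcal Dw$ be obtained from $w$ by multiplying
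its profile by $(x-x_0)/R$. We call $w$ an \emph{atom} on $J_T$, with center $x_0$
and scale $R$, if $w$ and $\mathcal Dw$ have a majorant $F$ with $\|F\|_{\cM}\le3$,
and
\[
\rho^{1/2}\big(|\widehat w(t,\xi)|+|\widehat{\mathcal Dw}(t,\xi)|\big)\le F_0(\rho)
\quad\text{for all }t\in J_T,\qquad\|F_0\|_Y\le1 .
\]
We set
\[
\|w\|_{Z_T}=\inf\Big\{\sum_j|c_j|(1+R_j/T)^\beta:\ w=\sum_jc_jw_j,\
w_j\text{ an atom of scale }R_j\Big\}.
\]
\end{definition}

For a free wave the second condition implies the first, with
$F=3\la\tau\ra_T^{-1}F_0$. So an atom on $J_{T'}$, continued as a free wave, is an
atom on all later intervals, and
\begin{equation}\label{eq:mono}
\|I_{T'}(f)\|_{Z_T}\le\|I_{T'}(f)\|_{Z_{T'}},\qquad T'\le T .
\end{equation}

\begin{lemma}\label{l:duhamel}
If $\omega f$ and $\mathcal D\omega f$ have a majorant $F$ with $\|F\|_{\cN}\le1$,
then $I_T(f)$ is a bounded multiple of an atom, with the same center and scale.
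Moreover,
\begin{equation}\label{eq:L1}
\|I_T(f)\|_{Z_T}\lesssim\sum_{\lambda\in2^\Z}\lambda^{1/4}\la\lambda\ra^3
\|P_\lambda f\|_{L^1(J_T\times\R^2)} .
\end{equation}
\end{lemma}

\begin{proof}
Taking $\tau=0$ gives the fixed time bound, with $F_0=2F^\flat(0,\cdot)$. For
$|\tau|\le1/T$ we use the majorant $2TF_0$. For other $\tau$, integration by parts in
time gives the majorant $(2F_0+F)/|\tau|$.

For \eqref{eq:L1}, cut $P_\lambda f$ into pieces supported over unit squares, and
restore the frequency localization. Apply the first statement to each piece, with
center in its square and scale $T(\lambda+\lambda^{-1})$, bounding the Fourier
transform by the $L^1$ norm.
\end{proof}

Given a solution on $[0,T^*]$, we put $d_T=I_T(M(u))$, so that
$u=e^{-it\omega}u_0+\sum_Td_T$. Our bootstrap assumption, with $\e_1=\e^{2/3}$, is
\begin{equation}\label{eq:boot}
\sup_{[0,T^*]}\|u(t)\|_{H^N}\le\e_1,\qquad
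\|d_T\|_{Z_T}\le\e_1T^{-\gamma}\quad\text{for all }T .
\end{equation}
Theorem \ref{t:global} will follow from two estimates.

\begin{proposition}\label{p:nonlinear}
If \eqref{eq:boot} holds, then $\|d_T\|_{Z_T}\lesssim\e_1^2T^{-\gamma}$ for all $T$.
\end{proposition}

\begin{proposition}\label{p:energy}
If \eqref{eq:boot} holds, then $\|u(t)\|_{H^N}^2\lesssim\e^2+\e_1^3$ on $[0,T^*]$.
\end{proposition}

\section{Linear and Bilinear Estimates}\label{s:bilinear}

\begin{lemma}\label{l:linear}
Let $v$ have frequencies $\lesssim\Lambda$.

(a) If $F$ is a majorant of $v$, then
\[
\|v\|_{L^2(J_T;L^\infty)}+\||D|^{-1/2}v\|_{L^2(J_T;L^\infty)}\lea\|F\|_{\cM}.
\]

(b) Let $v$ be a free atom with center $0$ and scale $R$, and let $0<\eta\ll1$. Let
$g$ be the Fourier transform of its profile. There is a free wave $v_\eta$, with
frequencies $\lesssim\Lambda$, whose corresponding function $g_\eta$ satisfies
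\begin{gather*}
\Big\|\sup_{|\xi|=\rho}\rho^{1/2}|g-g_\eta|\Big\|_Y\lea R\eta^{1/6},\qquad
|\nabla^jg_\eta|\lea R\eta^{-2j}\quad(j\ge0),\\
\|v_\eta(t)\|_{L^\infty}\lea R\eta^{-C}|t|^{-1}.
\end{gather*}
\end{lemma}

\begin{proof}
(a) On a dyadic annulus $\rho\sim\lambda$ away from $r_0$, stationary phase bounds
the kernel of $e^{-it\omega}$ by $\lambda^{3/2}/|t|$. On the annuli
$|\rho-r_0|\sim d\ll1$ the kernel is $O(d^{-1/2}/|t|)$, by \cite[Lemma 1]{FT}. The
$TT^*$ argument then gives $L^2\to L^2(J_T;L^\infty)$ bounds $\lea\lambda^{3/4}$ and
$\lea d^{-1/4}$. If $\rho^{1/2}|\widehat f|$ is bounded by a function of unit $Y$
norm, then the part of $f$ in the latter annuli has $L^2$ norm $O(d^{1/3})$. Hence
both dyadic sums converge, also with the factor $\lambda^{-1/2}$. This handles
$F^{lo}$ in \eqref{eq:Fmod} with $\mu=1$. The part bounded by $F^{hi}$ lies in
$L^2_{t,x}$, and we use Bernstein's inequality.

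(b) Integrating $\nabla g$ along rays from the annulus $\frac12\le\rho\le1$ gives
$|g|\lea R$. Remove smoothly the regions $\rho\lesssim\eta$ and
$|\rho-r_0|\lesssim\eta$; in the $Y$ norm this costs $\lea R\eta^{1/6}$. On
$\rho\gtrsim\eta$ we have $\|\nabla g\|_{L^6}\lesssim R\eta^{-1/3}$. By Morrey's
inequality, mollifying at scale $\eta^2$ changes $g$ there by $O(R\eta)$. Let
$g_\eta$ be the mollified function times the cutoff. The decay follows from the
kernel bounds in (a).
\end{proof}

We turn to the interactions. If $a,b,c$ are the sides of a triangle, we set
\[
\ell=\min(a+b-c,\ b+c-a,\ c+a-b),\qquad
\Phi=\omega(c)-\iota_1\omega(a)-\iota_2\omega(b),
\]
where $\iota_j=\pm1$. Then $0\le\ell\le\rho_{\min}:=\min(a,b,c)$, and by Heron's
formula the area is comparable to $(abc\,\ell)^{1/2}$. So for $|\xi|=c$ and $B\ge0$,
\begin{equation}\label{eq:heron}
c^{1/2}\int_{\R^2}\frac{B(|\zeta|,|\xi-\zeta|)}{|\zeta|^{1/2}|\xi-\zeta|^{1/2}}\,d\zeta
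\sim\iint\ell^{-1/2}B(a,b)\,da\,db .
\end{equation}
All such integrals are over $\ell>0$. By Schur's test,
\begin{equation}\label{eq:fixed}
\iint_{\ell\le\eta}\ell^{-1/2}g_1(a)g_2(b)\,da\,db\lesssim
\eta^{1/2}\|g_1\|_{L^2}\|g_2\|_{L^2}.
\end{equation}

\begin{lemma}\label{l:res}
(a) If $a,b,c\lesssim L$ with $L$ large, and $\rho_{\min}\lesssim L^{-2}$, then
$|\Phi|\gtrsim\rho_{\min}^{1/2}$.

(b) Suppose that $a,b>0$ and $\omega(a+b)=\omega(a)+\omega(b)$. Then $\omega'(a+b)$
exceeds both $\omega'(a)$ and $\omega'(b)$, and $\omega'(a)=\omega'(b)$ only if
$a=b=r_1$. The set where $\omega(a+b)>\omega(a)+\omega(b)$ is connected.
\end{lemma}

\begin{proof}
(a) Order the sides so that $a\le b\le c$. Since
$\omega'(\rho)\le\frac12\rho^{-1/2}+\frac32\rho^{1/2}$, we have
$\omega(c)-\omega(b)\le\frac12a^{1/2}+O(aL^{1/2})$, while $\omega(a)\ge a^{1/2}$. The
other combinations of signs give $|\Phi|\ge\omega(a)$.

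(b) Let $c=a+b$ and $p=ab$. Squaring twice shows that
$\omega(c)-\omega(a)-\omega(b)$ is a smooth positive multiple of
\[
P=(9p-4)c^2-4(1-p)^2 .
\]
On $P=0$ we have $4/9<p\le1/2$, because $c^2\ge4p$. There
\[
\partial_aP=2c(9p-4)+b\,\big(9c^2+8(1-p)\big)>0,
\]
and symmetrically for $\partial_bP$. Thus $\partial_aP=\partial_bP$ only if $a=b$, and
then $p=1/2$. This proves the claims on $\omega'$. It also shows that $\{P>0\}$ is
preserved when $a$ or $b$ increases, so this set is connected.
\end{proof}

As $\omega$ is semialgebraic, qualitative statements of this kind have polynomial
quantitative forms. Indeed, by the Tarski-Seidenberg theorem the best constants are
semialgebraic functions of the parameters, and a positive semialgebraic function of
$\eta$ is at least $\eta^C$ near $0$; see \cite{BCR}. We will also use the following
version of this principle.

\begin{lemma}\label{l:semi}
Let $\Theta(p,y)$ be a continuous semialgebraic function, $y\in\R^d$, such that no
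$\Theta(p,\cdot)$ vanishes on a ball. Let $O_\eta$ be a semialgebraic family of
compact subsets of its domain, with $|y|\le1/\eta$ on $O_\eta$. Then there is $C$
such that, for all small $\eta$ and all $p$,
\[
|\{y:\ (p,y)\in O_\eta,\ |\Theta(p,y)|\le\eta^C\}|\le\eta .
\]
\end{lemma}

\begin{proof}
By compactness, for each $\eta$ there is $\eta'\in(0,1]$ such that no fiber of
$O_\eta\cap\{|\Theta|\le\eta'\}$ contains a ball of radius $\eta^{d+1}$. The supremum
of such $\eta'$ is semialgebraic, so we may take $\eta'=\eta^C$. Each fiber then lies
within distance $\eta^{d+1}$ of its boundary, which is contained in an algebraic
hypersurface of bounded degree. So its measure is $O(\eta^2)$.
\end{proof}

The product of two free waves is governed by
\[
K(\sigma,c)=\iint\ell^{-1/2}\delta_0\big(\iota_1\omega(a)+\iota_2\omega(b)-\sigma\big)
g_1(a)g_2(b)\,da\,db,\qquad g_j\ge0 .
\]
We write $K^{\le\eta}$ and $K^\eta$ for the contributions of $\ell\le\eta$ and
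$\ell\sim\eta$. Here the measure is $da/\omega'(b)=db/\omega'(a)$, so H\"older's
inequality bounds the contribution of any set $\mathcal A$ of values of $a$ by
\begin{equation}\label{eq:holder}
\Big(\int_{\mathcal A}\ell^{-3/4}da\Big)^{2/3}\|g_1\|_{L^6}\|g_2\|_{L^6}.
\end{equation}

\begin{lemma}\label{l:conv}
Let $a,b,c\lesssim L$, with $L$ large.

(a) We have $\|K^\eta\|_{L^2_{\sigma,c}}\lesssim L^C\|g_1\|_{L^2}\|g_2\|_{L^2}$ and
$\|K^{\le\eta}\|_{L^s_{\sigma,c}}\lesssim L^C\eta^{c_0}\|g_1\|_{L^6}\|g_2\|_{L^6}$.

(b) For all $\tau$ and $c$,
\[
\iint_{\ell\le\eta}\ell^{-1/2}F(\tau-\Phi,a)g(b)\,da\,db\lesssim
L^C\eta^{c_0}\|F\|_{L^s}\|g\|_{L^2}.
\]

(c) There is an absolute constant $C_0$ with the following property. Restrict to
$a,b,c\gtrsim L^{-2}$, and let $\|g_j\|_Y\le1$ and $|\tau|\lesssim L^{-C_0}$. Then
$k(c)=K^{\le\eta}(\omega(c)-\tau,c)$ satisfies
\[
\|k\|_{L^\infty}\lesssim L^C,\qquad\|k\|_Y\lesssim L^C\eta^{1/6}.
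\]
The part of $k$ which comes from outside a fixed small neighborhood of
$(a,b,c)=(r_1,r_1,2r_1)$ is $O(L^C\eta^{1/6})$ pointwise.
\end{lemma}

\begin{proof}
(a) Pair $K^\eta$ with $B(\sigma,c)$, where $\|B\|_{L^2}=1$. Apply the Cauchy-Schwarz
inequality in $c$, and then in $(a,b)$. This bounds the contribution of a set
$\mathcal A$ of pairs $(a,b)$ by $L^{1/2}\|g_1(a)g_2(b)\|_{L^2(\mathcal A)}$, and the
first estimate follows.

For the second, normalize $g_j$ in $L^6$ and let
$\mathcal A=\{|\omega'(a)-\omega'(b)|\le\eta^{1/2}\}$. The only zero of $\omega''$ is
simple, so $|\mathcal A|\lesssim L^C\eta^{1/4}$, and $\mathcal A$ contributes
$O(L^C\eta^{1/12})$. Outside $\mathcal A$ we fix $\ell$ and change variables from
$(a,b)$ to $(\sigma,c)$. This map has bounded multiplicity and Jacobian at least
$\eta^{1/2}$, so the contribution is $O(L^C\eta^{1/4})$. Thus
$\|K^\eta\|_{L^2}\lesssim L^C\eta^{1/12}$. Interpolate with
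$K^\eta\lesssim L^C\eta^{-1/2}$ to get $\|K^\eta\|_{L^s}\lesssim L^C\eta^{1/18}$, and
sum dyadically.

(b) Since $s>2$, the function $\ell^{-1/2}1_{\ell\le\eta}$ has norm $O(\eta^{c_0})$ in
$L^{s'}(da)$. Use H\"older's inequality in $a$ and then in $b$, noting that
$|\partial_b\Phi|\gtrsim1$.

(c) By Lemma \ref{l:res}(b), the relations $\ell=\Phi=0$ and $\omega'(a)=\omega'(b)$
hold together only at $(r_1,r_1,2r_1)$. Hence, for $C_0$ large and away from this
point, $\ell+|\Phi|\lesssim L^{-C_0}$ implies $|\omega'(a)-\omega'(b)|\ge L^{-C}$.
Along the curve of integration this gives
$|d\ell/da|=|1\pm\omega'(a)/\omega'(b)|\ge L^{-C}$. As $\ell$ has a bounded number of
intervals of monotonicity, we get
$\int_{\ell\le\eta}\ell^{-3/4}da\lesssim L^C\eta^{1/4}$. Now use \eqref{eq:holder}.

Near $(r_1,r_1,2r_1)$ we have $g_1,g_2\le1$ and $\ell=a+b(a)-c$. Since
$\omega''(r_1)>0$, we have $-d^2\ell/da^2\sim1$. The maximum of $\ell$ is
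$\ell_*=2\omega^{-1}\big((\omega(c)-\tau)/2\big)-c$, and the contribution is
$O(\min(1,(\eta/|\ell_*|)^{1/2}))$. Finally $d\ell_*/dc\sim1$, because
$\omega'(2r_1)>\omega'(r_1)$. So the $L^6$ norm is $O(\eta^{1/6})$, and here
$c\notin\Sigma$.
\end{proof}

We now pass to general waves. By \eqref{eq:heron}, a product of waves with majorants
$F_1,F_2$ has a majorant comparable to
\[
(F_1\star F_2)(\tau,c)=\iiint\ell^{-1/2}F_1(\tau_1,a)F_2(\tau-\Phi-\tau_1,b)
\,d\tau_1\,da\,db .
\]
A conjugated factor corresponds to $\iota_j=-1$, and its majorant is reflected in
$\tau$. A bilinear symbol is simply estimated pointwise under the integral. It may
also depend on time. In that case we use its supremum plus its total variation in
$t$, at fixed frequencies. This is allowed because majorants control all
subintervals.

\begin{lemma}\label{l:star}
Let $\|F_j\|_{\cM}\le1$, with $\rho\lesssim\Lambda$ on the supports. Let $B_\eta$ be
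$F_1\star F_2$ with the factor $\rho_{\min}^{1/2}1_{\ell\le\eta}$ inserted. Then
\[
\|B_\eta\|_{\cN}\lea\eta^{c_0},\qquad\|F_1\star F_2\star F_3\|_{L^\infty}\lea1 .
\]
\end{lemma}

\begin{proof}
Take $L=\Lambda$ and decompose dyadically, $\rho_{\min}\sim\nu$. We use
\eqref{eq:Fmod} with
\begin{equation}\label{eq:mu}
\mu=\text{a small multiple of }\nu^{1/2}\ \text{ if }\nu\le L^{-2},\qquad
\mu=L^{-C_0}\ \text{ otherwise}.
\end{equation}
In both cases $\nu^{1/2}/\mu\lesssim L^C$. We claim that each piece has $\cN$ norm
$\lea\min(\eta,\nu)^{c_0}$, which suffices.

If exactly one factor is $F_j^{hi}$, Lemma \ref{l:conv}(b) gives this bound
pointwise. If both are, use the Cauchy-Schwarz inequality in $\tau_1$ and
\eqref{eq:fixed}. There remains $F_1^{lo}\star F_2^{lo}$, which is supported in
$|\tau|\lesssim\Lambda^{3/2}$. Where $|\tau|\ge\mu$ we write it as $|\tau|F^\sharp$
and apply Lemma \ref{l:conv}(a). Where $|\tau|<\mu$ we have $|\Phi|\le3\mu$. This part
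vanishes if $\nu\le L^{-2}$, by Lemma \ref{l:res}(a). Otherwise it is covered by Lemma
\ref{l:conv}(c).

In the trilinear estimate take $\mu=1$. Up to constants $\star$ is a convolution, so
the order of the factors is irrelevant. If two factors are of type $lo$, their product
is in $L^s\cap L^2$ by Lemma \ref{l:conv}(a), and we treat it as we treated $F^{hi}$.
If at least two are of type $hi$, use Young's inequality in $\tau$ with exponents
$(2,2,1)$ or $(\frac32,\frac32,\frac32)$, and then \eqref{eq:fixed} twice.
\end{proof}

\begin{proposition}\label{p:Z}
Let $k\in\{2,3\}$, and let $w_1,\dots,w_k$ have frequencies $\lesssim\Lambda$. Then
\begin{equation}\label{eq:Z}
\|I_TM_k(w_1,\dots,w_k)\|_{Z_T}\lea\prod_j\|w_j\|_{Z_T}.
\end{equation}
If $w_1$ and $w_2$ are free atoms of scale at most $T^{1-\delta}$, with any centers,
then
\begin{equation}\label{eq:gain}
\|I_TM_k(w_1,\dots,w_k)\|_{Z_T}\lea T^{-c_0\delta}\prod_{j\ge3}\|w_j\|_{Z_T},\qquad
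\|w_1w_2\|_{L^2(J_T\times\R^2)}\lea T^{-c_0\delta}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that the $w_j$ are atoms, with centers $x_j$ and scales $R_j$. Localize
the output to $|\xi|\sim\lambda$. With a smooth homogeneous partition of unity,
localize further so that a given input, the $i$-th, has frequency comparable to the
largest one. To this piece we assign the center $x_i$ and the scale
\[
R=\Lambda\max(T,R_i)/\min(1,\lambda).
\]
The operator $\mathcal D$ differentiates in $\xi$, and we keep the frequencies of the
other inputs fixed. If the derivative falls on the $i$-th profile, it replaces $w_i$
by $(R_i/R)\mathcal Dw_i$. If it falls on the symbol or the cutoffs, it gains a factor
$T^{-1}$, by \eqref{eq:symbols}. If it falls on the phase, it multiplies the symbol by
\[
tR^{-1}\big(\nabla\omega(\xi)\pm\nabla\omega(\xi_i)\big)=O(1).
\]
So by Lemmas \ref{l:star} and \ref{l:duhamel}, the piece is an atom times a constant
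$\lea\omega(\lambda)$. Since
$\sum_{\lambda\lesssim\Lambda}\omega(\lambda)\min(1,\lambda)^{-\beta}\lea1$, we obtain
\eqref{eq:Z}.

For \eqref{eq:gain}, the terms in which $\mathcal D$ falls on $w_1$, $w_2$, the symbol
or the cutoffs have already gained $T^{-\delta}$. In the other terms we fix
$\xi'=\xi_1+\xi_2$ and integrate in $\zeta=\xi_1$. From now on $a,b,c$ are the lengths
of $\xi_1,\xi_2,\xi'$. The phase is
\[
S=(x_1-x_2)\cdot\zeta+t\Psi(\zeta),\qquad
\Psi=\iota_1\omega(\zeta)+\iota_2\omega(\xi'-\zeta).
\]
Let $\varepsilon=T^{-\delta/10}$. We split smoothly into two regions.

\medbreak
\noindent{\bf Case 1. $a,b,c\gtrsim\varepsilon$ and $|\nabla S|\gtrsim\varepsilon T$.}
Integrate by parts once in $\zeta$. This introduces $(\varepsilon T)^{-1}$ times a
fixed symbol of order $-1$, evaluated at $\nabla S/(\varepsilon T)$. As $\nabla S$ is
affine in $t$, this symbol and its gradient have bounded variation in time. The
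derivative costs $T^{1-\delta}$ on a profile, and $\lea\varepsilon^{-3}$ elsewhere.
Lemma \ref{l:star}, or Lemma \ref{l:conv}(a) for the $L^2$ bound, therefore gives a
gain $\varepsilon^8$.

\medbreak
\noindent{\bf Case 2. The remaining region.}
Let $\mathbf n$ be a unit vector with $x_1-x_2\in\R\mathbf n$. Here either
$\ell\lesssim\varepsilon$, or $|\nabla\Psi\wedge\mathbf n|\lesssim\varepsilon$.

We claim that a level curve $\{\Psi=\sigma,\ \ell>0\}$ with $\sigma\ne0$ contains no
segment. Otherwise, by analyticity, $\Psi=\sigma$ on a half line. If
$\iota_1=\iota_2$, then $\Psi$ is unbounded there. If $\iota_1=-\iota_2$, it is
unbounded unless the line is orthogonal to $\xi'$, and then it tends to $0$. This
proves the claim. Since $\nabla\Psi\neq0$ for $\ell>0$, it follows that
$\nabla\Psi\wedge\mathbf n$ vanishes on no arc of the curve.

Apply Lemma \ref{l:semi} with $y=a$ and $p=(\xi',\sigma,\mathbf n)$, on the sets where
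$\ell,|\sigma|\ge\eta$ and $a,b,c\le1/\eta$. With $\eta=\varepsilon^{c_0}$, the
relevant values of $a$ form a set of measure at most $\eta$. By \eqref{eq:holder}, in
this region $K$ may be replaced by a function which is
\begin{equation}\label{eq:KE}
\lea K^{\le\sqrt\eta}(\sigma,c)+1_{c\ge\sqrt\eta}
\big(\eta^{5/12}+\eta^{-1/4}1_{|\sigma|\le\eta}\big),
\end{equation}
and supported in $c\lesssim\Lambda$, $|\sigma|\lesssim\Lambda^{3/2}$. Its $L^s$ and
$L^2$ norms are $\lea\eta^{c_0}$. This proves the bound for $w_1w_2$. It also settles
the case $k=3$: put the time cutoff on $w_3$ and argue as in Lemma \ref{l:star}.

For $k=2$, the region $\ell\le\sqrt\eta$ is covered by Lemma \ref{l:star}. The other two
terms in \eqref{eq:KE} must be integrated in $\sigma$ against
$\omega(c)\la\tau+\sigma-\omega(c)\ra_T^{-1}$. The first gives $\lea\eta^{5/12}$. The
second gives $O(\eta^{3/4})$ unless $\omega(c)/2\le|\tau|\le\Lambda^2$, since
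$\omega(c)\ge\eta^{1/4}$. In that range it has the form $|\tau|F^\sharp$, with
$\|F^\sharp\|_{L^s}\lea\eta^{1/s-1/4}\le\eta^{1/5}$. These gains absorb the factor
$\lambda^{-\beta}\lesssim\eta^{-1/200}$ which comes from the scale.
\end{proof}

\section{$L^2$ Estimates for the Cubic Hamiltonian}\label{s:L2}

In this section $I\subset J_T$ is an interval, $v$ has frequencies $\lesssim\Lambda$
and a majorant $F$, and $\|w\|_{V(I)},\|w'\|_{V(I)}\le1$. We estimate
\[
\cT_I(v,w,w')=\int_I\cH_3(v,w,w')\,dt .
\]
The three frequencies are $\xi_1+\xi_2+\xi_3=0$, and now
$\Phi=\sum\iota_j\omega(\rho_j)$. After taking absolute values, we may apply the
Cauchy-Schwarz inequality in the common rotation angle. This replaces $w$ and $w'$ by
radial functions with the same $L^2$ norms, and the measure by
$\ell^{-1/2}d\rho_1d\rho_2d\rho_3$.

\begin{proposition}\label{p:low}
Let $w,w'$ have frequencies $\lesssim L$, where $\Lambda\le L\le T$. Then
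\begin{equation}\label{eq:low1}
|\cT_I(v,w,w')|\lesssim L^C\|F\|_{\cM}.
\end{equation}
If $v$ is a free atom of scale $R$, then
\begin{equation}\label{eq:low2}
|\cT_I(v,w,w')|\lesssim(LR)^CT^{-c_0}.
\end{equation}
\end{proposition}

\begin{proof}
In \eqref{eq:low1}, the region $\ell\le T^{-4}$ is handled at fixed time by
\eqref{eq:fixed}. Elsewhere let $\rho_{\min}\sim\nu$, and split all three factors by
\eqref{eq:Vmod} and \eqref{eq:Fmod}, with $\mu$ as in \eqref{eq:mu}. Recall that the
symbol is $O(L^C\nu^{1/2})$.

If exactly one factor has high modulation, the first bound in Lemma \ref{l:conv}(a),
summed over $O(\log T)$ dyadic values of $\ell$, gives $L^C\nu^{1/2}\mu^{-1/2}$. If two
or three do, Young's inequality in $\tau$ and \eqref{eq:fixed} give $L^C\nu\mu^{-1}$.
Both bounds are summable in $\nu$. If none does, then $\nu>L^{-2}$. We then use Schur's
test in $(\rho_2,\rho_3)$; both integrals are bounded by Lemma \ref{l:conv}(c) with
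$g_2=1$.

To prove \eqref{eq:low2}, let $\eta=T^{-c_0}$ with $c_0$ small. We may assume that the
center is $0$ and, by \eqref{eq:low1}, that $L,R\ll\eta^{-1}$. By \eqref{eq:low1} and
Lemma \ref{l:linear}(b), we may replace $v$ by $\chi(t/T)v_\eta$. Here
$\chi\in C_0^\infty(\frac12,4)$ equals $1$ on $[1,2]$, and $w,w'$ are extended by zero.
By \eqref{eq:H3inf} and the decay of $v_\eta$, modulations of $w$ or $w'$ above
$T^{-1/2}$ contribute $O(\eta^{-C}T^{-1/4})$. So it suffices to bound the operator on
$L^2$ with kernel
\[
\mathcal K(\xi_2,\xi_3)=m_2\,g_\eta(\xi_1)\int\chi(t/T)e^{-it(\Phi-\tau)}dt,\qquad
|\tau|\lesssim T^{-1/2}.
\]
This kernel is $O(RL^CT\la T(\Phi-\tau)\ra^{-100})$, so only
$|\Phi|\lesssim T^{-1/2}$ matters. Set
\[
\Upsilon=\det\begin{pmatrix}0&\nabla_{\xi_2}\Phi\\
\nabla_{\xi_3}\Phi&\nabla_{\xi_2}\nabla_{\xi_3}\Phi\end{pmatrix}.
\]
By rotation and reflection invariance, $\Upsilon$ is a function of
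$(\rho_1,\rho_2,\rho_3)$. We split smoothly into three regions.

\medbreak
\noindent{\bf Case 1. $\ell\lesssim\eta^{1/2}$.}
If $\rho_{\min}\le L^{-2}$, then $\rho_{\min}\lesssim T^{-1}$ by Lemma \ref{l:res}(a),
and the Hilbert-Schmidt norm is $O(RL^CT^{-1/2})$. Otherwise use Schur's test and Lemma
\ref{l:conv}(c). A triple cannot be close to both $(r_1,r_1,2r_1)$ and
$(r_1,2r_1,r_1)$. Hence the kernel splits into two parts, for each of which one of the
two integrals gains $\eta^{1/12}$. The norm is $O(RL^C\eta^{1/24})$.

\medbreak
\noindent{\bf Case 2. $\ell\gtrsim\eta^{1/2}$ and $|\Upsilon|\lesssim\eta^{C_1}$.}
At a resonant triple with $\ell=0$ we have
\[
|\Upsilon|=\rho_1^{-1}\omega'(\rho_1)\,|\omega'(\rho_2)-\omega'(\rho_1)|\,
|\omega'(\rho_3)-\omega'(\rho_1)| .
\]
By Lemma \ref{l:res}(b) this is not identically zero, and the surface
$\{\Phi=0,\ \ell>0\}$ is connected. So the analytic function $\Upsilon$ vanishes on no
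open subset of this surface. By Lemma \ref{l:semi}, if $C_1$ is a large absolute
constant, then $(\rho_2,\rho_3)$ is confined to a set of measure at most $\eta$. This
remains true for $|\Phi|\lesssim T^{-1/2}$, since $\rho_1$ then moves by only
$O(T^{-1/2})$. After integration in $\rho_1$, the radial kernel is
$O(RL^C\eta^{-1/4})$. Its Hilbert-Schmidt norm is thus $O(RL^C\eta^{1/4})$.

\medbreak
\noindent{\bf Case 3. $\ell\gtrsim\eta^{1/2}$ and $|\Upsilon|\gtrsim\eta^{C_1}$.}
Here $|\nabla_{\xi_2}\Phi|,|\nabla_{\xi_3}\Phi|\ge\eta^C$. The map
\[
(t/T,\xi_2)\longmapsto\big(\Phi,\ (t/T)\nabla_{\xi_3}\Phi\big)
\]
has Jacobian $\pm(t/T)\Upsilon$. Localize $t/T$, $\xi_2$ and $\xi_3$ smoothly to
$O(\eta^{-C})$ small boxes, on each of which this map is bi-Lipschitz with constant
$\eta^{-C}$. For one box, the kernel $\mathcal K\mathcal K^*(\xi_2,\xi_2')$ is an
integral in $(t,t',\xi_3)$ with phase
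\[
t\big(\Phi(\xi_2,\xi_3)-\tau\big)-t'\big(\Phi(\xi_2',\xi_3)-\tau\big).
\]
If $|\xi_2-\xi_2'|\ge T^{-1/4}$, then the gradient of this phase in $(t/T,t'/T,\xi_3)$
is at least $\eta^CT^{3/4}$. Repeated integration by parts shows that the kernel is
$O(T^{-10})$. The remaining $\xi_2'$ are estimated by the pointwise bound, which gives
\[
\iint_{|\xi_2-\xi_2'|\le T^{-1/4}}|\mathcal K(\xi_2,\xi_3)\mathcal K(\xi_2',\xi_3)|
\,d\xi_2'\,d\xi_3\lesssim\eta^{-C}T^{-1/4}.
\]
By Schur's test the norm is $O(\eta^{-C}T^{-1/8})$, which suffices for small $c_0$.
\end{proof}

At higher frequencies we need the exact power of $\lambda$.

\begin{proposition}\label{p:high}
Let $w,w'$ have frequencies $\sim\lambda\ge\Lambda^2$. Then at each time
\begin{equation}\label{eq:high1}
|\cH_3(v,w,w')|\lea\lambda^{-1/2}\|v\|_{L^\infty}\|w\|_{L^2}\|w'\|_{L^2}.
\end{equation}
If also $\lambda\le T^3$ and $(\partial_t+i\omega)v=-i\omega f$, then
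\begin{equation}\label{eq:high2}
\lambda^{3/2}|\cT_I(v,w,w')|\lea\|F\|_{\cM}
+\lambda^{3/4}\||D|^{-1/2}v\|_{L^2(I;L^\infty)}+\lambda^{1/2}\|f\|_{L^1(I;L^\infty)}.
\end{equation}
\end{proposition}

\begin{proof}
Write $v=\la D\ra h+i|D|^{1/2}\phi$. Let $w_2$ be $w$ or $\bar w$, and $w_3$ be $w'$ or
$\bar w'$, according to the signs $\iota_2,\iota_3$. By \eqref{eq:H3}, $\cH_3(v,w,w')$
is a combination of the integrals of
$q_1\widehat h\,\widehat{w_2}\widehat{w_3}$ and
$q_2\widehat\phi\,\widehat{w_2}\widehat{w_3}$, where
\[
q_1=\frac{\rho_1^2-(\rho_2-\rho_3)^2}{(\rho_2\rho_3)^{1/2}},\qquad
q_2=\iota_3\frac{\xi_1\cdot\xi_3+\rho_1\rho_3}{\la\rho_2\ra\rho_3^{1/2}}
+\iota_2\frac{\xi_1\cdot\xi_2+\rho_1\rho_2}{\la\rho_3\ra\rho_2^{1/2}} .
\]
Since $\rho_2-\rho_3=\xi_1\cdot(\xi_3-\xi_2)/(\rho_2+\rho_3)$, these are polynomials in
$(\xi_1,\rho_1)$ without constant term. Their coefficients are smooth symbols in
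$(\xi_2,\xi_3)$, of order $-1$ and $-1/2$ respectively. Separating variables gives
\eqref{eq:high1}.

Next, substitute $2\xi_1\cdot\xi_3=\rho_2^2-\rho_3^2-\rho_1^2$, and likewise for
$\xi_1\cdot\xi_2$. Then $q_2$ becomes a polynomial in $\rho_1$, whose coefficients are
symbols in $(\rho_2,\rho_3)$ of order at most $1/2$. If $\iota_2=-\iota_3$, they vanish
for $\rho_2=\rho_3$. So for all signs
\begin{equation}\label{eq:factor}
q_2=\big(\iota_2\omega(\rho_2)+\iota_3\omega(\rho_3)\big)q_3,
\end{equation}
where $q_3$ is a polynomial in $\rho_1$ with coefficients of order $-1$.

\medbreak
\noindent{\bf Reduction of the term with $q_2$.}
By the fixed time bound, the part of $I$ within distance $\lambda^{-1/2}$ of its ends is
controlled by the second term in \eqref{eq:high2}. Restrict $w_2,w_3$ to the rest of
$I$, and mollify their profiles in time at scale $\lambda^{-1/2}$, keeping the supports
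inside $I$. The errors are $O(\lambda^{-1/4})$ in $L^2_{t,x}$, and are controlled by the
same term. The mollified waves have bounded $V$ norms, and
\[
\|(\partial_t+i\iota_j\omega)w_j\|_{L^2_{t,x}}\lesssim\lambda^{1/4}.
\]
Now use \eqref{eq:factor} to integrate by parts in time. The terms containing
$(\partial_t+i\iota_j\omega)w_j$ are
$\lea\lambda^{-3/4}\|\phi\|_{L^2(I;L^\infty)}$. What remains is the integral of
$q_3\widehat{\partial_t\phi}\,\widehat{w_2}\widehat{w_3}$, where
$\partial_t\phi=-\la D\ra\mathrm{Re}(v+f)$. The part with $f$ gives the last term in
\eqref{eq:high2}.

\medbreak
\noindent{\bf The resonant term.}
We are left with trilinear forms in $(v,w_2,w_3)$ whose symbols are $\lea\lambda^{-1}$.
It remains to show that a form with a bounded symbol is
$\lea\lambda^{-1/2}\|F\|_{\cM}$. By \eqref{eq:fixed} we may discard $\ell\le T^{-20}$, as
well as modulations of $w_2,w_3$ above $T^{20}$. So we may take $w_2,w_3$ to be modulated
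free waves. By Schur's test and symmetry, it suffices to prove, for fixed $\rho_2$ and
$\tau_0$, that
\[
\iint_{\ell\ge T^{-20}}\ell^{-1/2}F(\tau_0\pm\Phi,\rho_1)\,d\rho_1d\rho_3
\lea\lambda^{-1/2}\|F\|_{\cM}.
\]
Here $\ell=\rho_1\pm(\rho_3-\rho_2)$. Replacing $\rho_3$ by $\tau=\tau_0\pm\Phi$ produces
the factor $\lambda^{-1/2}$, and $\tau$ ranges over an interval of length $O(T^2)$. At
fixed $\tau$,
\[
\partial_{\rho_1}\ell=1\pm\omega'(\rho_1)/\omega'(\rho_3).
\]
For $\rho_1\gg1/\lambda$ this is $\sim1$, and H\"older's inequality handles both
$\la\tau\ra_T^{-1}F^\flat$ and $F^\sharp$. For $\rho_1\lesssim1/\lambda$ we have
$|\partial_{\rho_1}^2\ell|\sim\rho_1^{-3/2}\lambda^{-1/2}\gtrsim1$. Hence
$\int\ell^{-1/2}d\rho_1\lesssim\log T$, which handles $F^\flat$ because
$\rho_1\in\Sigma$. In the same region
\[
\iint\ell^{-s'/2}d\rho_1d\tau\sim\lambda^{1/2}\iint\ell^{-s'/2}d\rho_3d\rho_1\lesssim1,
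\]
which handles $F^\sharp$.
\end{proof}

\section{Proof of Proposition \ref{p:nonlinear}}\label{s:nonlinear}

Assume \eqref{eq:boot}. In $P_\lambda M_k$ some input has frequency $\gtrsim\lambda/k$.
So \eqref{eq:M1} and \eqref{eq:L1} give the crude bounds
\begin{equation}\label{eq:crude}
\|P_\lambda M(u(t))\|_{L^1}\lesssim\e_1^2\la\lambda\ra^{2-N},\qquad
\|d_T\|_{Z_T}+\|d_T\|_{V(J_T)}\lesssim\e_1^2T .
\end{equation}
We may therefore assume that $T$ is large. Note also that
\begin{equation}\label{eq:tail}
\|P_{>\Lambda}u(t)\|_{H^{10}}\lesssim\e_1T^{-10}.
\end{equation}

\medbreak
\noindent{\bf Decomposition of the solution.}
Cut the $L^q$ part of $u_0$ at height $\e T^{-40}$. This splits it into a function with
$L^1$ norm $O(\e T^\kappa)$, and one with $L^2$ norm $O(\e T^{-10})$. Next, if
$\|\widehat v\|_{C^\alpha}\le1$, then the part of $v$ at $\la x\ra\sim R$ has Fourier
transform $O(R^{-\alpha})$, with gradient $O(R^{1-\alpha})$. Hence
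\[
P_{\le\Lambda}e^{-it\omega}u_0=\sum_jc_jw_j+e',\qquad
\sum_j|c_j|R_j^\beta\lea\e,\qquad\|e'(t)\|_{L^2}\lesssim\e T^{-10},
\]
with free atoms $w_j$ and a free wave $e'$.

Decompose also each $P_{\le\Lambda}d_{T'}$ with $T'\le T^{1-2\delta}$ into atoms, using
\eqref{eq:boot}. These are free on $J_T$. Among all the atoms obtained so far, let
$u^{in}$ collect those with scale at most $T^{1-\delta}$, and let $e$ collect the others.
We have $R^\gamma\le T'^\gamma(1+R/T')^\beta$, and for $R>T^{1-\delta}$ we have
$1+R/T\lesssim T^{-\delta}(1+R/T')$. Thus on $J_T$
\begin{equation}\label{eq:dec}
P_{\le\Lambda}u=u^{in}+u^{out}+e+e',\qquad
u^{out}=\sum_{T^{1-2\delta}<T'\le T}P_{\le\Lambda}d_{T'},
\end{equation}
where $u^{in}=\sum c_jw_j$ and, using also \eqref{eq:mono},
\begin{equation}\label{eq:sizes}
\sum_j|c_j|R_j^\gamma\lea\e_1,\qquad
\|u^{out}\|_{Z_T}\lesssim\e_1T^{-\gamma(1-2\delta)},\qquad
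\|e\|_{Z_T}\lea\e_1T^{-\beta\delta}.
\end{equation}
For $1\le S\le T^{\delta_1}$, let $u^S$ be the part of $u^{in}$ with scales at most $S$.
Then
\begin{equation}\label{eq:uS}
\|u^{in}-u^S\|_{Z_T}+\|P_{\le\Lambda}u-u^S-e'\|_{Z_T}\lea\e_1S^{-\gamma}.
\end{equation}

\medbreak
\noindent{\bf The perturbative terms.}
Take $S=T^{\delta_1}$, and define the linear operator
\[
\mathcal L_Tw=2I_TM_2(u^S,P_{\le\Lambda}w).
\]
We claim that
\begin{equation}\label{eq:recursion}
d_T=f_T+\sum_{T^{1-2\delta}<T'\le T}\mathcal L_Td_{T'},\qquad
\|f_T\|_{Z_T}\lesssim\e_1^2T^{-\gamma(1+\delta_1/2)}.
\end{equation}
By \eqref{eq:L1}, \eqref{eq:M1} and \eqref{eq:tail}, the terms which contain
$P_{>\Lambda}u$ or $e'$, or have output frequency $\gg\Lambda$, are $O(\e_1^2T^{-8})$.
Into the others we insert \eqref{eq:dec}.

For the terms of degree at least four we need an $L^4$ bound. By \eqref{eq:gain},
$\|u^{in}\|_{L^4_{t,x}}\lea\e_1T^{-c_0\delta}$. For $u^{out}+e$ we interpolate Lemma
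\ref{l:linear}(a) with the $L^\infty L^2$ bound of atoms. Then \eqref{eq:M4} and
\eqref{eq:L1} give a contribution $\lea\e_1^4T^{-4\gamma(1-2\delta)}$.

In a cubic term, either two factors are $u^{in}$, or two are $u^{out}+e$. By Proposition
\ref{p:Z} it is $\lea\e_1^3(T^{-c_0\delta}+T^{-2\gamma(1-2\delta)})$.

The same proposition applies to $M_2(u^{in},u^{in})$, to $M_2(u^{out},u^{out})$, and to
the quadratic terms containing $e$. It also bounds the contribution of
$M_2(u^{in}-u^S,u^{out})$ by $\Lambda^C\e_1^2T^{-\gamma(1-2\delta+\delta_1)}$. As
$\gamma\ll\beta\delta$ and $\delta\ll\delta_1$, this proves \eqref{eq:recursion}.

\medbreak
\noindent{\bf Iteration.}
By \eqref{eq:Z}, \eqref{eq:low2} and \eqref{eq:L1} respectively,
\begin{gather*}
\|\mathcal L_Tw\|_{Z_T}\lea\|w\|_{Z_T},\qquad
\|\mathcal L_Tw\|_{V(J_T)}\lesssim T^{-c_0}\|w\|_{V(J_T)},\\
\|\mathcal L_Tw\|_{Z_T}\lea T\|w\|_{V(J_T)}.
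\end{gather*}
Fix an absolute integer $k$ with $(k-1)c_0\ge10$. Substitute \eqref{eq:recursion} into
itself until the remainder contains $k$ operators $\mathcal L$. This produces
$O(\log^kT)$ terms, and all the times involved exceed $T^{1-2k\delta}\ge T^{1/2}$.

By the first bound, the terms which end in some $f_{T'}$ are
\[
\lea\e_1^2T^{-\gamma(1+\delta_1/2)(1-2k\delta)}\le\e_1^2T^{-\gamma(1+\delta_1/4)}.
\]
The other terms end in some $d_{T'}$. For these we use \eqref{eq:crude}, then the second
bound $k-1$ times, and finally the third bound. The result is
$\lea\e_1^2T^{2-(k-1)c_0/2}\le\e_1^2T^{-3}$. Since $\kappa\ll\gamma\delta_1$, the
proposition follows.

\section{Proof of Proposition \ref{p:energy}}\label{s:energy}

\noindent{\bf Decay.}
Let $\Lambda\le S\le T^{\delta_1}$, and apply Lemma \ref{l:linear}(b) with $\eta=S^{-12}$
to the atoms of $u^S$. Together with \eqref{eq:uS}, this gives on $J_T$
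\begin{equation}\label{eq:split}
P_{\le\Lambda}u=v^S+r^S,\qquad\|v^S(t)\|_{L^\infty}\lea\e_1S^CT^{-1}.
\end{equation}
Here $v^S$ is free and includes $e'$. The remainder $r^S$ has a majorant of norm
$\lea\e_1S^{-\gamma}$, and obeys the same bound in $L^\infty L^2$. Take $S=T^{\delta_1}$,
and use Lemma \ref{l:linear}(a) and \eqref{eq:tail}. Interpolating with the energy bound,
and recalling that $1/r\ll\gamma\delta_1$, we obtain
\begin{equation}\label{eq:decay}
\|u\|_{L^\infty(J_T;W^{3,\infty})}+\|u\|_{L^2(J_T;W^{3,r})}
\lesssim\e_1T^{-\gamma\delta_1/2}.
\end{equation}
So the last term in \eqref{eq:E2} has integral $O(\e_1^4)$. The $L^2$ norm of $u$ is
controlled by the conserved Hamiltonian. In view of \eqref{eq:E1}, it remains to show that
for large $T$ the cubic terms in \eqref{eq:E2} have integral $O(\e_1^3T^{-\kappa})$ over
$J_T$.

\medbreak
\noindent{\bf Short time intervals.}
Let $\gamma_1=\gamma\delta_3/2$, and fix a dyadic $\lambda\in[\Lambda,T^2]$. With
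$S=T^{\delta_3}$, divide $J_T$ into $O(\lambda^{3/2})$ intervals $I$, each carrying at most
the fraction $\lambda^{-3/2}$ of each of the integrals
\[
\int_{J_T}dt,\qquad\int_{J_T}\|u\|_{W^{3,r}}^2dt,\qquad
\int_{J_T}\||D|^{-1/2}r^S\|_{L^\infty}^2dt .
\]
Let $v=(i\lambda_1^{-3/2}\omega)^ju_{\lambda_1}$, with $1\le\lambda_1\le\Lambda/4$ and
$0\le j\le2n$. Let $w,w'$ be dyadically localized, and let $\lambda'\lesssim\lambda$ be the
larger of their frequencies. We claim that
\begin{equation}\label{eq:key}
\lambda'^{3/2}|\cT_I(v,w,w')|\lesssim\e_1T^{-\gamma_1}\|w\|_{V(I)}\|w'\|_{V(I)}.
\end{equation}

The multiplier which defines $v$ has a kernel bounded in $L^1$. It also preserves free
atoms up to a factor $\Lambda^C$, since their profiles have Fourier transform $\lea R$. So
$v$ inherits the decompositions \eqref{eq:uS} and \eqref{eq:split}.

If $\lambda'\le T^{\delta_2}$, we use \eqref{eq:uS} with $T^{\delta_1}$ in place of $S$.
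Proposition \ref{p:low}, and \eqref{eq:H3inf} for $e'$, give \eqref{eq:key} with the
constant
\[
\e_1T^{C\delta_2}\big(T^{-\gamma\delta_1}+T^{C\delta_1-c_0}\big).
\]
If $\lambda'>T^{\delta_2}$, we use \eqref{eq:split}. Since $|I|\le T\lambda^{-3/2}$,
\eqref{eq:high1} bounds the constant for $v^S$ by $\Lambda^C\e_1S^C\lambda'^{-1/2}$. The
wave $r^S$ solves the equation in Proposition \ref{p:high} with $f=P_{\le\Lambda}M(u)$, and
$\|f\|_{L^\infty}\lesssim\|u\|_{W^{1,r}}^2$. By Lemma \ref{l:linear}(a) and the choice of
$I$, \eqref{eq:high2} bounds its constant by
$\Lambda^C(\e_1S^{-\gamma}+\e_1^2\lambda^{-1})$. This proves \eqref{eq:key}.

\medbreak
\noindent{\bf The solution on a short interval.}
Next we show that
\begin{equation}\label{eq:short}
\|u_\mu\|_{V(I)}\lesssim\e_1\mu^{-N}\qquad\text{for }1\le\mu\lesssim\lambda .
\end{equation}
Let $A_j=\max_{\mu\le32^j\lambda}\mu^N\|u_\mu\|_{V(I)}$, and consider the equation for
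$u_\mu$. By \eqref{eq:M2}, the terms of degree at least three have $L^1(I;L^2)$ norm
\[
\lesssim\mu^{3/2-N}\e_1\int_I\|u\|_{W^{1,r}}^2dt\lesssim\e_1\mu^{-N}.
\]
The same holds for the quadratic terms with both frequencies $\gtrsim\Lambda$, as in
\eqref{eq:tail}. The other quadratic terms are $M_2(u_{\lambda_1},u_{\lambda_2})$ with
\[
\lambda_1\le\min(\lambda_2,\Lambda/4),\qquad\mu/32\le\lambda_2\le32\max(\mu,\Lambda).
\]
We estimate them by duality, using \eqref{eq:key}. For each fixed $j$ this gives
\[
A_j\lesssim\e_1+T^{-\gamma_1/2}A_{j+1}.
\]
The equation also gives directly $A_j\lesssim\e_1T\lambda^{3/2}\le\e_1T^4$. Iterating a
fixed number of times, we obtain \eqref{eq:short}.

\medbreak
\noindent{\bf Estimate of the cubic terms.}
Decompose the cubic terms of \eqref{eq:E2} dyadically, with frequencies
$1\le\lambda_1\le\lambda_2\sim\lambda_3$. Every factor carries at least one $\omega$, so
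the powers of $\omega$ cost at most $\lambda_1^{3/2}\lambda_3^{2N}$.

The terms with $\lambda_1>\Lambda/4$ contribute $O(\e_1^3T^{-8})$, by \eqref{eq:M2} and the
$H^N$ bound. Among the others, those with $\lambda_3>T^2$ contribute $\lea\e_1^3T^{-1/2}$,
by \eqref{eq:high1} and \eqref{eq:decay}. For $\lambda_3\le T^2$ we use the intervals
associated to $\lambda=\max(\lambda_3,\Lambda)$. By \eqref{eq:key} and \eqref{eq:short},
each interval contributes
\[
\lea\e_1^3\lambda^{-3/2}T^{-\gamma_1}.
\]
There are $O(\lambda^{3/2})$ intervals and $O(\log^2T)$ choices of frequencies. The total
is $\lea\e_1^3T^{-\gamma_1}$, which suffices because $\kappa\ll\gamma_1$.

\section{Proof of the Main Theorem}\label{s:main}

\begin{proof}[Proof of Theorem \ref{t:local}]
Replace $\omega$ by $\omega1_{\rho\le\nu}$ in \eqref{eq:u}, and truncate the data in the same
way. This is an ordinary differential equation which conserves $\cH$. The proof of
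\eqref{eq:E1} with $W=H^2$ applies to it uniformly in $\nu$. So its solutions exist on
$[0,1]$, with $H^N$ norm $O(\|u_0\|_{H^N})$.

For two small solutions $u,u'$ of \eqref{eq:u}, write
$\nabla\cH(u)-\nabla\cH(u')=B(t)(u-u')$. By \eqref{eq:M2}, the symmetric operator $B$ is close
to the identity on $L^2$, and $\partial_tB$ is bounded. Since $i\omega$ is skew,
\[
\frac d{dt}\la B(u-u'),u-u'\ra=\la(\partial_tB)(u-u'),u-u'\ra .
\]
With a continuity argument, this gives uniqueness. For two truncated solutions with
parameters $\nu\le\nu'$, the same identity holds up to an error $O(\nu^{-1})$. So they
converge in $C([0,1];L^2)$, and hence in $C([0,1];H^{N-1})$, to a solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Suppose that \eqref{eq:boot} holds on $[0,T^*]$; this is true for $T^*=0$. For small $\e$,
Propositions \ref{p:nonlinear} and \ref{p:energy} improve the constant $\e_1=\e^{2/3}$ in
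\eqref{eq:boot} to $O(\e)$. By Theorem \ref{t:local}, the solution extends to $T^*+1$ with
$H^N$ norm $O(\e)$. By \eqref{eq:L1} and the first bound in \eqref{eq:crude}, increasing
$T^*$ by $(1+T^*)^{-1}$ changes each $\|d_T\|_{Z_T}$ by $O(\e^2(1+T^*)^{-1})$. So
\eqref{eq:boot} holds on the longer interval, and by induction it holds for all $T^*$.

This proves global existence and the $H^N$ bound. It also shows that \eqref{eq:boot} holds
with a multiple of $\e$ in place of $\e_1$, so \eqref{eq:decay} gives the pointwise decay.
Finally, the fixed time bound for atoms and \eqref{eq:tail} give
$\sup_t\|d_T(t)\|_{L^2}\lea\e T^{-\gamma}$. Hence the profile of $u$ converges in $L^2$ at
the rate $\e t^{-\gamma/2}$. Its limit $u_+$ lies in $H^N$, by the uniform bound. The theorem
follows with $\theta=\gamma\delta_1/2$.
\end{proof}

\end{document}
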